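\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{itheorem}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newenvironment{pf}{\medskip\noindent{\it Proof --- \ }}{\hfill\nobreak$\Box$\par\bigbreak}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbf E}
\newcommand{\dd}{\mathfrak d}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\setcounter{tocdepth}{1}
\baselineskip 15pt
\title{On good recursive towers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A recursive tower is a sequence of curves over a finite field obtained by iterating a self-correspondence. It is {\it good} if the number of rational points grows linearly with the genus. The classical sufficient condition for goodness is that some rational place splits completely, that only finitely many places ramify, and that the different exponents are bounded by a constant times the ramification indices. We prove that this condition is also necessary, as had been suspected. We deduce that the limit of a good recursive tower is a rational number, so that no recursive tower attains the Drinfeld--Vl\u adu\c t bound over a field of non-square order, and that passing to the Galois closure does not change the limit. Arbitrary wild ramification is allowed.
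\end{abstract}
\maketitle

\section*{Introduction}

Let $C$ and $D$ be smooth, projective and geometrically connected curves over a finite field $\F_q$, and let $\pi_1,\pi_2$ be two finite separable morphisms from $D$ to $C$. Put $C_0=C$, and for $n\geq1$ let $C_n$ be the normalization of
$$\{(z_1,\dots,z_n)\in D^n,\ \pi_2(z_i)=\pi_1(z_{i+1})\text{ for }1\leq i<n\}.$$
Forgetting the last coordinate gives morphisms $\cdots\to C_2\to C_1\to C_0$, the last of which is $\pi_1$. Following \cite{elkies} and \cite{HP}, we call this sequence a {\it recursive tower} if every $C_n$ is geometrically connected and the genus $g_n$ of $C_n$ tends to infinity. In most examples $C$ is the projective line, $D$ is given by an equation $f(X,Y)=0$, and the function field of $C_n$ is $\F_q(x_0,\dots,x_n)$ with $f(x_i,x_{i+1})=0$.

The {\it limit} of the tower is $\lambda=\lim|C_n(\F_q)|/g_n$. It is at most $\sqrt q-1$ by \cite{DV}. The tower is {\it good} if $\lambda>0$ and {\it optimal} if $\lambda=\sqrt q-1$. A rational point of some $C_m$ is {\it split} (or is a {\it splitting place}) if it splits completely in $C_n$ for all $n\geq m$. The {\it ramification locus} is the set of points of $C$ over which some $C_n\to C$ ramifies. The ramification is {\it $b$-bounded} if for every $n$, at every point of $C_n$, the different exponent of $C_n\to C$ is at most $b$ times the ramification index.

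\par\bigskip
A tower with a split point, a finite ramification locus and $b$-bounded ramification is good, by Hurwitz's formula. This criterion accounts for the optimal towers of Garcia and Stichtenoth (\cite{GS95}, \cite{GS96}) and for the many examples found since, among them the towers of \cite{BBGS} over all non-prime fields. The purpose of this article is to show that there is no other way for a recursive tower to be good.

Stichtenoth asked, for arbitrary towers, whether a number of points proportional to the degree forces a split point, and whether a genus proportional to the degree forces a finite ramification locus. Duursma, Poonen and Zieve (\cite{DPZ}) showed that both answers are negative. Their towers are not constructed recursively, and for good recursive towers the three properties are listed as suspected but not known in Beelen's survey \cite[\S3.1]{survey}. The partial results we know of concern the split points and use a graph attached to the correspondence (\cite{beelen}). Beelen, Garcia and Stichtenoth (\cite[Theorem 4.10]{BGS}) obtain a split point under conditions on the number of places above the ramification locus. Hallouin and Perret (\cite{HP}) describe the asymptotic number of points of each degree, assuming that the singularities of the fiber products contribute negligibly.\footnote{To our recollection, the Oldenburg thesis of D.~Kuhn, which we have not been able to consult, carries this method further and settles the question of split points outside an exceptional case. We claim no priority for the cases it covers.}

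\par\medskip
Our first main result is the following (see Prop.~\ref{fewnonsplit} and Theorem~\ref{different}, which are more precise):

\begin{itheorem}
A recursive tower over $\F_q$ is good if and only if it has a split point, its ramification locus is finite, and its ramification is $b$-bounded for some $b$.
\end{itheorem}

One point about the definition should be made clear. If $f(x_n,Y)$ becomes reducible over $\F_q(x_0,\dots,x_n)$, the equation no longer determines a tower, and a factor has to be chosen at each step. Theorems 1 and 2 hold whenever the choices are invariant under a shift of the indices, because such a tower is recursive in our sense over one of its own levels (\S\ref{equations}). We prove nothing about aperiodic choices.

The proof of Theorem 1 gives exact formulas for the asymptotic number of points and the asymptotic genus. They lead to our second result (see Theorem~\ref{rational}):

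\begin{itheorem}
The limit of a recursive tower over $\F_q$ is a rational number. In particular, if $q$ is not a square, no recursive tower over $\F_q$ is optimal.
\end{itheorem}

Good towers of Galois covers are needed in coding theory, and the Galois closures of several particular recursive towers have been shown to be good by a study of their ramification (\cite{GS07}, \cite{zaytsev}, \cite{BBGS2}). Our third result is that this always happens (see Theorem~\ref{galois}):

\begin{itheorem}
If $(C_n)$ is a good recursive tower over $\F_q$, the Galois closures of the covers $C_n\to C$ form a tower over $\F_q$ with the same limit.
\end{itheorem}

Let us describe the ideas of the proofs. The curve $C_n$ maps to $C_m$ in $n-m+1$ ways, one for each block of $m$ consecutive coordinates. In a good tower all these maps have the same degree. They therefore all lose the same number of rational points, and their differents all have the same degree. Comparing the first block with the last shows that almost all rational points of $C_m$ are split when $m$ is large.

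For the ramification, we view a point of $C_n$ above $x\in C$ as a random path through $x$, and measure its different with respect to $x$. The equality of degrees shows that in the limit the future of the path alone produces the whole different, and that so does its past. Since past and future are independent, the limiting different is a constant $\delta_x$. This gives the boundedness of the ramification, together with linear equations for the $\delta_x$.

Theorems 2 and 3 use one more ingredient, a result of Bella\"iche (\cite[\S2.3]{bellaiche}): over a finite field, a correspondence with no invariant function has at most one invariant divisor up to a scalar. In a good tower this divisor is supplied by the split points. None is left for the points of unbounded ramification, and this fact controls the wild ramification there.

\tableofcontents

\section{Recursive towers}

\subsection{Windows}
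In all this article, $k$ is a field which is either finite or algebraically closed. A {\it curve} over $k$ is smooth, projective and geometrically connected. If $p:Y\to X$ is a finite separable morphism of curves, a point of $X(k)$ {\it splits completely} in $p$ if it has $\deg p$ preimages in $Y(k)$.

We define recursive towers and their split points over $k$ as in the introduction, and we fix such a tower. For $i=1,2$ we write $d_i=\deg\pi_i$. We denote by $e_i(z)$ and $\dd_i(z)$ the ramification index and the different exponent of $\pi_i$ at $z$, and we put $R_i=\sum_z\dd_i(z)[z]$. Since $g_n\to\infty$, one has $d_1\geq2$. A set $S$ of points of $C$ is {\it complete} if $\pi_1^{-1}(S)=\pi_2^{-1}(S)$.

For $0\leq i\leq j\leq n$, the {\it window}
$$p^n_{i,j}:C_n\to C_{j-i}$$
is the morphism induced by $(z_1,\dots,z_n)\mapsto(z_{i+1},\dots,z_j)$. When $i=j$, this is to be read as the point $\pi_2(z_i)$, or $\pi_1(z_{i+1})$, of $C$. The window is separable of degree $d_2^id_1^{n-j}$. The words ``above'' and ``below'' refer to the initial windows $p^n_{0,m}$ unless another is named. Exchanging $\pi_1$ and $\pi_2$ gives the {\it transposed} tower, which has the same curves, with the windows in reverse order.

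\subsection{Splitting rate and genus}
Put $\chi_n=(2g_n-2)/d_1^n$. By Hurwitz's formula this sequence is non-decreasing, with a limit $\chi\in(0,\infty]$. If $k$ is finite, put $\nu_n=|C_n(k)|/d_1^n$. This sequence is non-increasing, with a limit $\nu\geq0$. One has $\lambda=2\nu/\chi$, so the tower is good if and only if $\nu>0$ and $\chi<\infty$.

The tower is {\it balanced} if $d_1=d_2$, and we then write $d$ for this degree. The following is well known (see \cite{HP}).

\begin{lemma}\label{balanced} A good tower is balanced.\end{lemma}
\begin{pf}
The window $p^n_{n,n}$ gives $|C_n(k)|\leq d_2^n|C(k)|$, so $\nu>0$ implies $d_1\leq d_2$. Choose $m$ with $g_m\geq2$. The window $p^n_{n-m,n}$ gives $g_n-1\geq d_2^{n-m}$, so $\chi<\infty$ implies $d_2\leq d_1$.
\end{pf}

\subsection{Towers given by an equation}\label{equations}
Consider a tower of function fields $F_0\subset F_1\subset\cdots$ over $\F_q$. This means that the steps are finite and separable, that $\F_q$ is the full constant field, and that the genus tends to infinity.

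\begin{lemma}
Assume that there are an integer $s\geq1$ and an $\F_q$-endomorphism $\phi$ of $\bigcup F_n$ such that $F_{n+s}=F_n\cdot\phi(F_n)$ for all large $n$. Then for suitable $m\geq0$ and $s'\geq1$, the fields $F_{m+s'n}$, $n\geq0$, are the function fields of a recursive tower.
\end{lemma}
\begin{pf}
The inseparable degree $p^e$ of $F_{n+s}/\phi(F_n)$ is the same for all large $n$. The pair $(\phi^a,as)$ also satisfies the hypothesis, with inseparable degree $p^{ae}$, so we may assume that $p^e$ is a power of $q$. The separable closure of $\phi(F_n)$ in $F_{n+s}$ is $F_{n+s}^{p^e}$. Replacing $\phi$ by $x\mapsto\phi(x)^{1/p^e}$, we may thus assume that $e=0$.

Put $G_n=F_{m+sn}$ with $m$ large. Since $G_{n+1}=G_n\cdot\phi(G_n)$ and $\phi(G_{n-1})\subset G_n$, the degrees $[G_{n+1}:G_n]$ are non-increasing. After enlarging $m$, they are all equal to some $d_1$. Let $C$ and $D$ have function fields $G_0$ and $G_1$, let $\pi_1^\ast$ be the inclusion and let $\pi_2^\ast=\phi$. The ring of rational functions of the $n$-fold fiber product has dimension $d_1^n$ over $G_0$ and maps onto $G_n$. It is therefore equal to $G_n$.
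\end{pf}

The lemma applies to $F_n=\F_q(x_0,\dots,x_n)$ as soon as $x_i\mapsto x_{i+s}$ extends to an endomorphism. This is automatic, with $s=1$, if $f(x_n,x_{n+1})=0$ and $f(x_n,Y)$ is irreducible over $F_n$ for all $n$. The limit and the three properties of Theorem 1 are unchanged on passing to a subsequence of the tower. Hence Theorems 1 and 2 hold for all these towers, whether or not $f$ is separable in $X$.

\subsection{The directed graph of arcs}\label{arcs}
A point of $C_n$ is not determined by its images in $D$, because of the normalization. We remove this difficulty by using formal arcs instead of points.

Let $\Omega$ be a separable closure of $k((t))$, with its valuation $\val$. Let $X$ be a curve and $\xi:k(X)\to\Omega$ a $k$-embedding. The valuation determines a closed point of $X$, the {\it center} of $\xi$, and the closure $K_\xi$ of the image of $\xi$ is the completion of $k(X)$ at that point. We call $\xi$ an {\it arc} of $X$ if the algebraic extension $\Omega/K_\xi$ is separable. Every closed point is the center of an arc.

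Let $Y\to X$ be finite and separable. The image of an arc of $Y$ is an arc of $X$. Conversely, if $\xi$ is an arc centered at $x$, then $k(Y)\otimes_{k(X)}K_\xi$ is the product of the completions of $k(Y)$ at the points above $x$. This gives the following fact, which we use constantly.
\begin{itemize}
\item[($\ast$)] The arc $\xi$ has $\deg(Y/X)$ lifts to $Y$. Every point $y$ above $x$ is the center of a lift $\eta$, and the number of lifts centered at $y$ is the local degree $[K_\eta:K_\xi]$.
\end{itemize}

Let $\Gamma$ be the directed graph whose vertices are the arcs of $C$ and whose edges are the arcs of $D$, with source $\pi_1$ and target $\pi_2$. Each vertex has $d_1$ outgoing and $d_2$ incoming edges. By a {\it path} we mean a directed path, possibly of length $0$. As $k(C_n)$ is a tensor product of $n$ copies of $k(D)$, the arcs of $C_n$ are exactly the paths $w$ of length $n$. For $n\geq1$, the field $K_w$ is the compositum of the fields of the edges of $w$. Windows correspond to taking segments of paths.

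For a vertex $v$, we write $K_v^+$ (resp. $K_v^-$) for the compositum of the fields $K_w$, where $w$ runs over the paths starting (resp. ending) at $v$. If a path $w$ ends at $v$ and is centered at a rational point $Q$, then by ($\ast$),
\begin{equation}\label{splitcrit}
Q\text{ is split}\iff K_v^+\subset K_w.
\end{equation}

\subsection{Invariant divisors}

\begin{lemma}\label{nofunction}
There is no non-constant $h\in\bar k(C)$ with $h\circ\pi_1=h\circ\pi_2$.
\end{lemma}
\begin{pf}
Otherwise $\bar k(C_n)$ would be generated by $n$ conjugates of $\bar k(D)$ over $\bar k(h)$. Its degree over $\bar k(h)$ would be bounded by that of a normal closure of $\bar k(D)$, whereas it is at least $d_1^n$.
\end{pf}

A divisor $E$ on $C_{\bar k}$ with real coefficients is {\it invariant} if $\pi_1^\ast E=\pi_2^\ast E$. The next proposition, with its proof, is a reformulation of \cite[\S2.3]{bellaiche}. Related uniqueness statements for unramified complete sets are in \cite{HP} and \cite{raju}.

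\begin{prop}\label{unique}
If $k$ is finite, an invariant divisor of degree $0$ is zero. In particular, the invariant divisors form a real vector space of dimension at most $1$.
\end{prop}
\begin{pf}
The conditions on the divisor are linear with integer coefficients, so it suffices to treat an integral divisor $E$. The group of $\bar k$-points of the Jacobian of $C$ is torsion, so a positive multiple of $E$ is the divisor of a function $h$. Then $(h\circ\pi_1)/(h\circ\pi_2)$ is a constant, hence a root of unity. By Lemma~\ref{nofunction} applied to a power of $h$, the function $h$ is constant, and $E=0$.
\end{pf}

\section{Split points}

In this section the tower is balanced, and we are in one of the two following cases.
\begin{itemize}
\item[(A)] The field $k$ is finite. We put $\epsilon_m=\nu_m-\nu$.
\item[(B)] The field $k$ is algebraically closed and $\chi<\infty$. We put $\epsilon_m=\chi-\chi_m$.
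\end{itemize}
In both cases $\epsilon_m\to0$, and the transposed tower has the same $\epsilon_m$.

\subsection{The defect of a window}

\begin{lemma}\label{defect}
For every window $p:C_n\to C_m$, one has
\begin{equation}\label{eqdefect}
\sum_{Q\in C_m(k)}\bigl(d^{n-m}-|p^{-1}(Q)(k)|\bigr)\leq\epsilon_md^n.
\end{equation}
Consequently:
\begin{itemize}
\item[(a)] At most $\epsilon_md^n$ points of $C_m(k)$ fail to split completely in $p$.
\item[(b)] The map $p$ is ramified at no more than $\epsilon_md^n$ points of $C_n(k)$.
\end{itemize}
\end{lemma}
\begin{pf}
In case (A), the sum is $d^{n-m}|C_m(k)|-|C_n(k)|=d^n(\nu_m-\nu_n)$. In case (B), it is $\sum_P(e_P-1)$, where $e_P$ is the ramification index of $p$ at $P$. This is at most the degree of the different of $p$, which is $d^n(\chi_n-\chi_m)$. This proves (\ref{eqdefect}). The term of $Q$ is at least $1$ if $Q$ does not split completely, and it is at least the number of ramified points in $p^{-1}(Q)(k)$. This gives (a) and (b).
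\end{pf}

\subsection{Almost all points are split}

\begin{prop}\label{fewnonsplit}
At most $2\epsilon_md^m$ points of $C_m(k)$ are not split.
\end{prop}
\begin{pf}
Let $\Sigma$ be a finite set of non-split points of $C_m(k)$. Choose $r$ such that no point of $\Sigma$ splits completely in $p^{m+r}_{0,m}$. For $n\geq m$, consider the {\it last} window $p=p^n_{n-m,n}$. Let $U_n$ be the set of points $P\in C_n(k)$ such that $p(P)\in\Sigma$ and $p$ is unramified at $P$.

Let $w$ be a path centered at $P\in U_n$, and let $w'$ be its final segment of length $m$. Then $K_w=K_{w'}$. By the choice of $r$, some path of length $r$ starting at the end of $w'$ has a field not contained in $K_{w'}$. Since $w$ and $w'$ have the same end, $P$ does not split completely in $p^{n+r}_{0,n}$. By Lemma~\ref{defect}(a),
$$|U_n|\leq\epsilon_nd^{n+r}.$$
The other rational points of $p^{-1}(\Sigma)$ are ramified, so there are at most $|\Sigma|d^{n-m}/2$ of them. Applying (\ref{eqdefect}) to $p$, we get
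$$\tfrac12|\Sigma|\,d^{n-m}-\epsilon_nd^{n+r}\leq\epsilon_md^n.$$
We divide by $d^n$ and let $n$ tend to infinity.
\end{pf}

\begin{cor}\label{existsplit}
In case (A), the curve $C_m$ has at least $(\nu-\epsilon_m)d^m$ split points. In particular, a balanced tower with $\nu>0$ has a split point.
\end{cor}
Indeed, $|C_m(k)|=(\nu+\epsilon_m)d^m$. Note that no hypothesis on the genus is needed here.

\subsection{The points below split points}

Being split is a condition on the paths that leave a vertex. We now show that it propagates in both directions.

\begin{prop}\label{propagation}
Let $w_0$ be a path centered at a split point, and let $L=K_{w_0}$. Let $u$ be a vertex in the connected component of $w_0$ in the undirected graph underlying $\Gamma$. Then $K_u^+=K_u^-=L$, and some path $w$ starting at $u$ satisfies $K_w=L$.
\end{prop}
\begin{pf}
Call a path $w$ {\it generating} if $K_w=L$. Its center is then rational, since $L$ has residue field $k$. Let $X^+$ (resp. $X^-$) be the set of vertices $u$ that lie on a generating path and satisfy $K_u^+\subset L$ (resp. $K_u^-\subset L$). By (\ref{splitcrit}), the end of $w_0$ is in $X^+$.

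Let $u\in X^+$, and let $w$ be a generating path of length $m$ having $u$ in position $j$. The $d^{n-m}$ paths of length $n$ that begin with $w$ are all generating, since $K_u^+\subset L$. By ($\ast$), their centers are $d^{n-m}$ distinct points of $C_n(k)$. For $n$ large, $\epsilon_{n-j}d^n<d^{n-m}$, so by Lemma~\ref{defect}(b) the window $p^n_{j,n}$ is unramified at one of them. The final segment of the corresponding path is a generating path starting at $u$.

We may therefore assume that $j=0$. Suppose that some path of length $r$ ending at $u$ has a field not contained in $L$. Then none of our $d^{n-m}$ points splits completely in $p^{n+r}_{r,n+r}$. Lemma~\ref{defect}(a) gives $d^{n-m}\leq\epsilon_nd^{n+r}$, which is false for $n$ large. Hence $u\in X^-$.

The same arguments apply to the transposed tower. Thus $X^+=X^-$, and we call this set $X$. Every $u\in X$ is the origin of a generating path and the end of another, and $K_u^+=K_u^-=L$.

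Finally, consider an edge from $u\in X$ to $u'$. Appending it to a generating path that ends at $u$ gives a generating path through $u'$, and $K_{u'}^+\subset K_u^+=L$. So $u'\in X$. By symmetry, the source of an edge ending in $X$ is in $X$. Hence $X$ contains the whole component.
\end{pf}

We denote by $S$ the set of points of $C(k)$ that lie below a split point of some $C_m$.

\begin{cor}\label{setS}
There are positive integers $e_x$, for $x\in S$, with the following properties.
\begin{itemize}
\item[(i)] Every point of $C_n$ above $x\in S$ is rational and has ramification index at most $e_x$ over $x$, with equality if it is split.
\item[(ii)] The set $S$ is complete, and for $z\in\pi_1^{-1}(S)$ the numbers $e_{\pi_1(z)}/e_1(z)$ and $e_{\pi_2(z)}/e_2(z)$ are equal integers.
\item[(iii)] In case (A), the divisor $E_S=\sum_{x\in S}e_x^{-1}[x]$ is invariant and has degree $\nu$.
\item[(iv)] In case (B), the set $T=C(k)-S$ is finite and complete.
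\end{itemize}
\end{cor}
\begin{pf}
Let $v$ be a vertex centered at $x\in S$, and put $L=K_v^+$ and $e_x=[L:K_v]$. Every point above $x$ is the center of a path $w$ starting at $v$, and $K_w\subset L$. By the proposition, $K_w=L$ if the point is split. As there is such a point, $L/K_v$ is finite and totally ramified, and (i) follows.

A point $z$ of $D$ with $\pi_1(z)=x$ or $\pi_2(z)=x$ is the center of an edge $\zeta$ joining $v$ to a vertex $u$. By the proposition and (\ref{splitcrit}), $K_u^+=L$ and the center of $u$ is in $S$. Both numbers in (ii) are equal to $[L:K_\zeta]$.

The invariance of $E_S$ is a restatement of (ii). By (i) and Prop.~\ref{fewnonsplit}, there are $d^n/e_x+o(d^n)$ points of $C_n$ above $x\in S$. The rational points that are not above $S$ are not split, so their number is $o(d^n)$. Hence $\nu=\deg E_S$. Finally, the points of $T$ are non-split points of $C_0$, so (iv) follows from Prop.~\ref{fewnonsplit} and (ii).
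\end{pf}

In case (B), the points of $T$ will be called the {\it cusps} of the tower.

\section{The different}

In this section $k$ is algebraically closed.

\subsection{Local preliminaries}
By a {\it local field} we mean a complete discretely valued subfield of $\Omega$, containing $k$, over which $\Omega$ is separable. For an extension $L/K$ of local fields, let $\delta(L/K)$ be the different exponent divided by $[L:K]$. If $s$ is a uniformizer of $K$, put
$$\tau(K)=\val(s)>0,\qquad\sigma(K)=\val(ds/dt),$$
where $d/dt$ is extended to $\Omega$ in the only possible way. The separability of $\Omega/K$ ensures that $ds/dt\neq0$. If $s'$ is a uniformizer of $L$, then $ds/ds'$ generates the different of $L/K$. The chain rule thus shows that $\sigma(K)$ does not depend on $s$, and that
\begin{equation}\label{sigma}
\sigma(K)-\sigma(L)=\tau(K)\,\delta(L/K).
\end{equation}
In particular, when $L$ grows, $\sigma(L)$ does not increase and $\delta(L/K)$ does not decrease.

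\begin{lemma}\label{subadd}
For two extensions $L,L'$ of $K$, one has $\delta(LL'/K)\leq\delta(L/K)+\delta(L'/K)$.
\end{lemma}
\begin{pf}
Let $\alpha$ generate the ring of integers of $L$ over that of $K$, and let $f$ and $g$ be its minimal polynomials over $K$ and $L'$. The different of $LL'/L'$ divides $g'(\alpha)$. This divides $f'(\alpha)$, which generates the different of $L/K$ (see \cite[Chapter III, \S6]{serre}). We conclude by the transitivity of the different.
\end{pf}

\subsection{The limiting different}

\begin{theorem}\label{different}
Assume that the tower is balanced and that $\chi<\infty$. There are real numbers $\delta_x\geq0$, for $x\in C(k)$, with the following properties.
\begin{itemize}
\item[(i)] One has $\sum_x\delta_x=\chi-\chi_0$.
\item[(ii)] If $v$ is a vertex centered at $x$, then $\delta_x$ is the supremum of $\delta(K_w/K_v)$ over the paths $w$ starting at $v$. In particular, the ramification is $b$-bounded for $b=\chi-\chi_0$.
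\item[(iii)] The ramification locus is $\{x,\ \delta_x>0\}$. It has at most $2(\chi-\chi_0)$ elements.
\item[(iv)] The number $\sigma_\ast(v)=\sigma(K_v)-\tau(K_v)\delta_x$, where $x$ is the center of $v$, is constant on each connected component of $\Gamma$.
\item[(v)] The divisor $\Delta=\sum_x\delta_x[x]$ satisfies
\begin{equation}\label{logeq}
\pi_1^\ast\Delta-R_1=\pi_2^\ast\Delta-R_2.
\end{equation}
\end{itemize}
\end{theorem}
\begin{pf}
Let $v$ be a vertex centered at $x$. We choose a doubly infinite path through $v$ at random. Its future is built by picking at each step one of the $d$ outgoing edges, and its past by picking at each step one of the $d$ incoming edges, all choices being uniform and independent. Let $w_{a,c}$ be the segment that goes $a$ steps into the past and $c$ steps into the future, and put
$$Z_{a,c}(x)=\delta(K_{w_{a,c}}/K_v).$$
This random variable is non-decreasing in $a$ and $c$.

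Put $n=a+c$. The path $w_{a,c}$ is uniformly distributed among the $d^n$ lifts of $v$ by $p^n_{a,a}$. By ($\ast$), the expectation $\E\,Z_{a,c}(x)$ is $d^{-n}$ times the sum of the different exponents of $p^n_{a,a}$ over $x$. It does not depend on $v$, and Hurwitz's formula gives
\begin{equation}\label{hurwitz}
\sum_x\E\,Z_{a,c}(x)=\chi_{a+c}-\chi_0.
\end{equation}

Let $Z^+(x)$, $Z^-(x)$ and $Z(x)$ be the limits of $Z_{0,a}(x)$, $Z_{a,0}(x)$ and $Z_{a,a}(x)$ as $a\to\infty$. By (\ref{hurwitz}) and monotone convergence,
$$\sum_x\E\,Z^+(x)=\sum_x\E\,Z^-(x)=\sum_x\E\,Z(x)=\chi-\chi_0<\infty.$$
Since $Z^+(x)\leq Z(x)$ and $Z^-(x)\leq Z(x)$, the three variables are almost surely finite and equal. But $Z^+(x)$ depends only on the future and $Z^-(x)$ only on the past. Two independent random variables that are almost surely equal are almost surely constant. We call this constant $\delta_x$, and (i) is proved.

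A given path $w$ starting at $v$ is the beginning of the future with positive probability, so $\delta(K_w/K_v)\leq\delta_x$. As $\delta_x$ is a limit of such numbers, (ii) follows. If $K_w\neq K_v$, then $\delta(K_w/K_v)\geq1/2$. So $\delta_x\geq1/2$ on the ramification locus and $\delta_x=0$ elsewhere, and (iii) follows from (i).

By (\ref{sigma}), for almost every doubly infinite path through $v$, the infimum of $\sigma(K_w)$ over its finite segments $w$ is $\sigma_\ast(v)$. Let $\zeta$ be an edge from $v$ to $v'$. The random path through $v$, conditioned to leave by $\zeta$, has the same law as the random path through $v'$, conditioned to arrive by $\zeta$. Both conditions have probability $1/d>0$, so $\sigma_\ast(v)=\sigma_\ast(v')$. This is (iv).

Let $z$ be the center of $\zeta$. By (\ref{sigma}),
$$\frac{\sigma(K_\zeta)-\sigma_\ast(v)}{\tau(K_\zeta)}=e_1(z)\delta_{\pi_1(z)}-\dd_1(z),\qquad
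\frac{\sigma(K_\zeta)-\sigma_\ast(v')}{\tau(K_\zeta)}=e_2(z)\delta_{\pi_2(z)}-\dd_2(z).$$
Every point of $D$ is the center of an edge, so (v) follows from (iv).
\end{pf}

We can now prove Theorem 1. A good tower over $\F_q$ is balanced by Lemma~\ref{balanced}. It has a split point by Corollary~\ref{existsplit}. Its ramification is $b$-bounded and its ramification locus is finite by Theorem~\ref{different}, applied over $\bar\F_q$. Conversely, a split point gives $\nu>0$, and the two other properties give $\chi<\infty$ by Hurwitz's formula.

\subsection{Examples}
Equation (\ref{logeq}) involves only $\pi_1$ and $\pi_2$. It often determines $\Delta$, or shows that it cannot exist, with no computation on the higher levels.

\begin{example}
The optimal tower of \cite{GS95} over $\F_{r^2}$ is defined by $X^{r-1}Y^r+Y=X^r$. At the point $z=(0,0)$, the function $X$ is a uniformizer and $Y=X^r-X^{r^2+r-1}+\cdots$. Thus $e_1(z)=1$, $\dd_1(z)=0$, $e_2(z)=r$ and $\dd_2(z)=(r-1)(r+2)$. Equation (\ref{logeq}) gives $\delta_0=r+2$, which is the known bound for the ramification of this tower.
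\end{example}

\begin{example}
The tower of Feng and Rao over $\F_8$ is defined by $XY^3+Y=X^3$. It is shown in \cite{GS96} that it is not good. Here is a short proof. Suppose that $\chi<\infty$. At $(0,0)$ one has $Y=X^3+\cdots$, so (\ref{logeq}) gives $\delta_0=3\delta_0-2$, that is $\delta_0=1$. At $(0,\infty)$, the function $U=1/Y$ is a uniformizer and $X=U^2+U^9+\cdots$, so $e_1=2$ and $\dd_1=8$. Theorem~\ref{different}(ii) then gives $\delta_0\geq4$, a contradiction.
\end{example}

\section{The limit of a good tower}

In \S\ref{secrational} and \S\ref{secgalois}, the field $k$ is finite and the tower is good, except in Corollary~\ref{beta}. The set $S$ and the divisor $E_S$ are those of the tower over $k$. The set of cusps $T$ and the divisor $\Delta$ are those of the tower over $\bar k$. A split point over $k$ remains split over $\bar k$, so $S\cap T=\emptyset$. Since $\deg E_S=\nu>0$, Prop.~\ref{unique} shows that
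\begin{equation}\label{line}
\text{every invariant divisor is a real multiple of }E_S.
\end{equation}

\subsection{Rationality}\label{secrational}

\begin{theorem}\label{rational}
The divisor $\Delta$ has rational coefficients, and
$$\lambda=\frac{2\sum_{x\in S}e_x^{-1}}{2g_0-2+\deg\Delta}\in\Q.$$
\end{theorem}
\begin{pf}
The formula is $\lambda=2\nu/\chi$, combined with Corollary~\ref{setS}(iii) and Theorem~\ref{different}(i). Consider (\ref{logeq}) as a linear system for an unknown divisor supported on the ramification locus. It has integer coefficients and a real solution, so it has a rational solution $\Delta_0$. By (\ref{line}), $\Delta=\Delta_0+cE_S$ for some $c\in\R$.

Let $v$ be a vertex over $\bar k$ centered at a point $x\in S$. By Prop.~\ref{propagation}, $K_v^+$ is the field of a single path starting at $v$. By Theorem~\ref{different}(ii), $\delta_x=\delta(K_v^+/K_v)$, which is rational. Hence $c$ is rational.
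\end{pf}

A tower that is not good has limit $0$, so this proves Theorem 2.

Let $\beta_r$ be the limit of the number of closed points of degree $r$ of $C_n$ divided by $g_n$. The next statement is the main theorem of \cite{HP}, freed from its hypothesis on the singular points.

\begin{cor}\label{beta}
For any recursive tower over $\F_q$, at most one of the $\beta_r$ is non-zero.
\end{cor}
\begin{pf}
The limit of the tower over $\F_{q^r}$ is $\lambda_r=\sum_{s\mid r}s\beta_s$. The set $S$ is the same for all $r$ such that $\lambda_r>0$, by (\ref{line}). So is $e_x$, which is the largest ramification index above $x$. Hence the non-zero $\lambda_r$ are all equal. If $\beta_r$ and $\beta_s$ were both positive with $r<s$, we would have $\lambda_{rs}\geq\lambda_r+s\beta_s>\lambda_r>0$.
\end{pf}

\subsection{The Galois closure}\label{secgalois}
The completions of the Galois closure are composita of fields of paths, and the different of a compositum is in general larger than that of its factors. The two following lemmas, in which we work over $\bar k$, show that the bound $\delta_x$ nevertheless survives. We say that $u$ is an {\it ancestor} of $v$ if there is a path from $u$ to $v$.

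\begin{lemma}\label{ancestors}
If $v$ is centered at a cusp, the infimum of $\tau(K_u)$ over the ancestors $u$ of $v$ is $0$.
\end{lemma}
\begin{pf}
For an edge from $u$ to $u'$ centered at $z$, one has $\tau(K_u)/\tau(K_{u'})=e_1(z)/e_2(z)$. By ($\ast$), the infimum of $\tau(K_u)/\tau(K_v)$ over the ancestors of $v$ therefore depends only on the center $x$ of $v$. Call it $m_x\in[0,1]$. An ancestor of the source of an edge is an ancestor of its target, so
$$e_2(z)\,m_{\pi_2(z)}\leq e_1(z)\,m_{\pi_1(z)}\quad\text{for all }z.$$
Since $T$ is finite and complete, the divisor $M=\sum_{x\in T}m_x[x]$ satisfies $\pi_2^\ast M\leq\pi_1^\ast M$. Both sides have degree $d\deg M$, so $M$ is invariant. Its support is disjoint from $S$, hence $M=0$ by (\ref{line}).
\end{pf}

\begin{lemma}\label{compositum}
Let $w_1,\dots,w_r$ be paths starting at a vertex $v$ centered at $x$, and let $N$ be the compositum of their fields. Then $\delta(N/K_v)\leq\delta_x$.
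\end{lemma}
\begin{pf}
If $x$ is not a cusp, then by Prop.~\ref{propagation} the field $N$ is contained in the field of a single path starting at $v$, and we apply Theorem~\ref{different}(ii).

Let $x$ be a cusp. Let $w$ be a path from an ancestor $u$ to $v$, and let $y$ be the center of $u$. The compositum $N'$ of the fields of the concatenated paths $ww_1,\dots,ww_r$ contains $N$. By Lemma~\ref{subadd} and Theorem~\ref{different}(ii), $\delta(N'/K_u)\leq r\delta_y$. Using (\ref{sigma}) and Theorem~\ref{different}(iv), we get
$$\sigma(N)\geq\sigma(N')\geq\sigma(K_u)-r\delta_y\tau(K_u)=\sigma_\ast(v)-(r-1)\delta_y\tau(K_u).$$
The numbers $\delta_y$ are bounded, and $\tau(K_u)$ can be made arbitrarily small by Lemma~\ref{ancestors}. Hence $\sigma(N)\geq\sigma_\ast(v)$, which by (\ref{sigma}) is the inequality to be proved.
\end{pf}

\begin{theorem}\label{galois}
Let $\tilde C_n\to C$ be the Galois closure of $C_n\to C$, and let $\tilde d_n$ be its degree. Then $\tilde C_n$ is geometrically connected over $k$, and its genus $\tilde g_n$ and number of points satisfy
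$$\nu\leq\frac{|\tilde C_n(k)|}{\tilde d_n}\leq\nu_n,\qquad\chi_n\leq\frac{2\tilde g_n-2}{\tilde d_n}\leq\chi.$$
In particular, the tower $(\tilde C_n)$ has limit $\lambda$.
\end{theorem}
\begin{pf}
Let $v$ be a vertex centered at $x$, over $k$ or over $\bar k$. The completion of the Galois closure at a point above $x$ is the compositum of the fields of the $d^n$ paths of length $n$ starting at $v$.

Work first over $k$, with $x\in S$. This compositum is contained in $K_v^+$, which is totally ramified of degree $e_x$ over $K_v$. So the points of $\tilde C_n$ above $x$ are rational, and there are at least $\tilde d_n/e_x$ of them. It follows that $\tilde C_n$ is geometrically connected, and that $|\tilde C_n(k)|\geq\nu\tilde d_n$.

Over $\bar k$, Hurwitz's formula and Lemma~\ref{compositum} give
$$(2\tilde g_n-2)/\tilde d_n\leq\chi_0+\sum_x\delta_x=\chi.$$
The two remaining inequalities hold because $\tilde C_n$ is a separable cover of $C_n$.
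\end{pf}

\subsection{Complements and questions}

\subsubsection{An invariant differential}
Beelen and Bouw (\cite{BB}) construct good towers from correspondences that preserve a differential equation, the split points being the zeros of a solution. In the opposite direction, every good tower preserves a differential whose zeros lie in $S$.

\begin{prop}
For a good recursive tower over a finite field $k$, there are an integer $n\geq1$ and a non-zero rational $n$-differential $\omega$ on $C_{\bar k}$ such that
$$\pi_1^\ast\omega=\pi_2^\ast\omega,\qquad\dv\omega=n\bigl(\tfrac2\lambda E_S-\Delta\bigr).$$
\end{prop}
\begin{pf}
By Theorem~\ref{rational}, the divisor $\frac2\lambda E_S-\Delta$ has rational coefficients and degree $2g_0-2$. As the $\bar k$-points of the Jacobian are torsion, there is an $\omega$ with the stated divisor for some $n$. One has $\dv\pi_i^\ast\omega=\pi_i^\ast\dv\omega+nR_i$, which does not depend on $i$ by (\ref{logeq}). So $\pi_1^\ast\omega/\pi_2^\ast\omega$ is a root of unity, and we replace $\omega$ by a power.
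\end{pf}

\subsubsection{Characteristic zero}
Elkies (\cite{elkies}) asked whether optimal recursive towers are always modular. Over $\C$, the condition on the genus is already enough to force arithmeticity. Our results reduce this to the case of \'etale correspondences of orbifolds, where the argument is that of Mochizuki (\cite{mochizuki}).

\begin{prop}
Let $(C_n)$ be a balanced recursive tower over $\C$ with $g_n=O(d^n)$. Then $C$ is the compactified quotient of the upper half-plane $\mathcal H$ by an arithmetic Fuchsian group $G$, and the correspondence $D$ is induced by an element of the commensurator of $G$.
\end{prop}
\begin{pf}
Give each $x\in C-T$ the weight $e_x$, so that $\delta_x=1-1/e_x$. Above a cusp $x$, the curve $C_n$ has $o(d^n)$ points by Prop.~\ref{fewnonsplit}. The ramification indices there are thus unbounded, and $\delta_x=1$. The orbifold $C-T$ has Euler characteristic $-\chi_0-\deg\Delta=-\chi<0$, so it is $G\backslash\mathcal H$ for a lattice $G$ in $\mathrm{PSL}_2(\R)$.

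By Corollary~\ref{setS}(ii), $D-\pi_1^{-1}(T)$ has an orbifold structure for which $\pi_1$ and $\pi_2$ are both coverings. It is therefore $G'\backslash\mathcal H$, where $G'$ has finite index in $G$ and in $\gamma^{-1}G\gamma$ for some $\gamma\in\mathrm{PSL}_2(\R)$, and $\pi_1$ and $\pi_2$ are induced by $1$ and $\gamma$. By a theorem of Margulis (\cite[Chapter IX]{margulis}), a non-arithmetic lattice has finite index in its commensurator. If $G$ were not arithmetic, the compactified quotient of $\mathcal H$ by its commensurator would carry a function contradicting Lemma~\ref{nofunction}.
\end{pf}

\subsubsection{Two questions}
Equation (\ref{logeq}) is a necessary condition for $\chi<\infty$. We have not shown how to recognize, from $\pi_1$ and $\pi_2$ alone, that the wild ramification at the cusps does respect the bound it predicts.

\begin{question} Is there an algorithm that decides whether a given recursive tower is good?\end{question}

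Our arguments rest on the fact that all the windows of a given length have the same target. This fails when the factors of a reducible equation are chosen without periodicity.

\begin{question} Does Theorem 1 remain true for such aperiodic towers?\end{question}

\begin{thebibliography}{99}

\bibitem{BBGS2} A. Bassa, P. Beelen, A. Garcia and H. Stichtenoth, {\it Galois towers over non-prime finite fields}, Acta Arith. 164 (2014); arXiv:1311.1779.

\bibitem{BBGS} A. Bassa, P. Beelen, A. Garcia and H. Stichtenoth, {\it Towers of function fields over non-prime finite fields}, Mosc. Math. J. 15 (2015).

\bibitem{beelen} P. Beelen, {\it Graphs and recursively defined towers of function fields}, J. Number Theory 108 (2004).

\bibitem{survey} P. Beelen, {\it A survey on recursive towers and Ihara's constant}, arXiv:2203.03310.

\bibitem{BB} P. Beelen and I. Bouw, {\it Asymptotically good towers and differential equations}, Compos. Math. 141 (2005); arXiv:math/0405449.

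\bibitem{BGS} P. Beelen, A. Garcia and H. Stichtenoth, {\it On towers of function fields over finite fields}, in Arithmetic, geometry and coding theory (AGCT 2003), S\'emin. Congr. 11, Soc. Math. France, 2005.

\bibitem{bellaiche} J. Bella\"iche, {\it On self-correspondences on curves}, arXiv preprint, 2020.

\bibitem{DV} V. Drinfeld and S. Vl\u adu\c t, {\it The number of points of an algebraic curve}, Funct. Anal. Appl. 17 (1983).

\bibitem{DPZ} I. Duursma, B. Poonen and M. Zieve, {\it Everywhere ramified towers of global function fields}, in Finite fields and applications, Lecture Notes in Comput. Sci. 2948, Springer, 2004, 148--153.

\bibitem{elkies} N. Elkies, {\it Explicit modular towers}, in Proceedings of the 35th Allerton Conference on Communication, Control and Computing, 1998.

\bibitem{GS95} A. Garcia and H. Stichtenoth, {\it A tower of Artin--Schreier extensions of function fields attaining the Drinfeld--Vl\u adu\c t bound}, Invent. Math. 121 (1995).

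\bibitem{GS96} A. Garcia and H. Stichtenoth, {\it On the asymptotic behaviour of some towers of function fields over finite fields}, J. Number Theory 61 (1996).

\bibitem{GS07} A. Garcia and H. Stichtenoth, {\it On the Galois closure of towers}, in Recent trends in coding theory and its applications, AMS/IP Stud. Adv. Math. 41, 2007.

\bibitem{HP} E. Hallouin and M. Perret, {\it Recursive towers of curves over finite fields using graph theory}, Mosc. Math. J. 14 (2014); arXiv:1212.3465.

\bibitem{raju} R. Krishnamoorthy, {\it Correspondences without a core}, Algebra Number Theory 12 (2018).

\bibitem{margulis} G. Margulis, {\it Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{mochizuki} S. Mochizuki, {\it Correspondences on hyperbolic curves}, J. Pure Appl. Algebra 131 (1998).

\bibitem{serre} J.-P. Serre, {\it Local fields}, Graduate Texts in Mathematics 67, Springer, 1979.

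\bibitem{zaytsev} A. Zaytsev, {\it The Galois closure of the Garcia--Stichtenoth tower}, Finite Fields Appl. 13 (2007).

\end{thebibliography}

\end{document}
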